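\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\newcommand{\Thetabar}{\overline{\Theta}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\EK}{EK}
\DeclareMathOperator{\pr}{pr}
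\DeclareMathOperator{\Nrd}{Nrd}

\newtheorem*{thmn}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{On the weights of Eisenstein mod $p$ Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weight part of Serre's conjecture for all totally odd sums of two
mod $p$ characters, over every totally real field and for every prime $p$, by
constructing holomorphic Eisenstein series of non-parallel weight modulo powers
of $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a totally real field and let
$$\rhobar:G_F\to\GL_2(\Fpbar)$$
be continuous and totally odd. A \emph{weight} is an irreducible
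$\Fpbar$-representation of $\GL_2(\bigO_F/p)$. The weight part of Serre's
conjecture asks in which weights the Hecke eigenvalues of $\rhobar$ occur. The
expected answer is a locally defined set $W(\rhobar)$, introduced by Buzzard,
Diamond and Jarvis \cite{bdj} for $p$ unramified in $F$, and extended to the
general case in \cite{schein} and \cite{blgg}.

Gee \cite{gee} proved the conjecture for regular weights, assuming that $p\ge5$
is unramified in $F$, that $\rhobar$ is modular, that
$\rhobar|_{G_{F(\zeta_p)}}$ is irreducible, and that certain ordinary lifts
exist. By \cite{blgg}, \cite{gk}, \cite{newton} and \cite{gls} it is known for
all weights and all odd $p$, for modular $\rhobar$ with the same irreducibility
hypothesis (slightly strengthened if $p=5$).

The question makes sense for every maximal ideal of the Hecke algebra. In this
paper we answer it for all the Eisenstein ones. The terms in the following
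statement are defined in section \ref{defs}, and $\epsbar$ is the mod $p$
cyclotomic character.

\begin{thmn}
Let $p$ be any prime, let $F$ be any totally real field, and let
$\rhobar=\chi_1\oplus\chi_2$ be any totally odd sum of two continuous characters
$G_F\to\Fpbar^\times$. Then $\rhobar$ is modular of weight $\sigma$ if and only
if $\sigma\in W(\rhobar)$.

More precisely, let $D$ be a totally definite quaternion algebra over $F$ which
is split above $p$. Then $\rhobar$ is modular of weight $\sigma$ for $D$ if and
only if $\sigma\in W(\rhobar)$ and $\rhobar|_{G_{F_v}}$ is an unramified twist of
$1\oplus\epsbar$ at each finite place $v$ at which $D$ ramifies.
\end{thmn}

We do not assume that $\rhobar$ is modular, and there is no regularity or
genericity condition. The prime $p$ may be $2$ and may be arbitrarily ramified
in $F$, and $\rhobar|_{G_{F(\zeta_p)}}$ may be scalar. As a consequence we
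determine all the cohomological weights and types of the cuspidal Hilbert
eigenforms in characteristic zero which give rise to $\rhobar$ (Corollary
\ref{lifts}). We also obtain mod $p$ eigenforms of partial weight one (Remark
\ref{wtone}). As in \cite{gee}, the level away from $p$ is not optimised. Since
a maximal ideal only determines a semisimple representation, we make no claim
about which non-split extensions arise from lattices.

For $F=\Q$ the modularity of reducible representations is obtained from
classical Eisenstein series; see \cite{bm}, and \cite{fkp} for the non-split
case. Congruences of the same kind in parallel weight over $F$ are studied in
\cite{fr}. When $F\ne\Q$, however, the weights in $W(\rhobar)$ are indexed by
sets $J$ of embeddings of $F$, and Eisenstein series in characteristic zero can
only account for the empty set and the full set. The other weights are in
general not ordinary. The residually reducible lifting theorems of \cite{sw},
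\cite{pan} and \cite{dt} require $p$ to be odd, and require ordinarity unless
$p$ splits completely.

Our proof uses no lifting theorem. The main idea is that the missing Eisenstein
series exist modulo $p^N$. Let $\alpha$ and $\beta$ be tuples of non-negative
integers, supported on $J$ and on its complement respectively. A series of the
shape
$$\sum_{(x,y)\bmod\text{units}}\ \prod_\tau\tau(x)^{\alpha_\tau}\tau(y)^{\beta_\tau}\,q^{xy}$$
makes sense modulo $p^N$ if the level forces the relevant units to be $1$ modulo
$p^N$. (Such congruences for units appear as a necessary condition for
reducibility in \cite{dim}.) On the ordinary locus this series is a moment of
Katz's Eisenstein measure \cite{katz}. We show that, after multiplication by a
constant independent of $N$, it is a holomorphic form of weight
$1+\alpha+\beta$ and level prime to $p$ on the whole Hilbert modular variety.
For this we use a variant of the Eisenstein--Kronecker classes of Kings and
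Sprang \cite{ks}, whose relation to Katz's measure is studied in \cite{gam}.

It remains to pass from coherent cohomology to quaternionic forms without
changing the weight. We use that the Hodge--Tate spectral sequence degenerates
up to torsion which is bounded independently of the level. For large $N$ our
form therefore gives a non-zero \'etale class. We arrange that it has cuspidal
type at a prime $\ell\equiv-1\pmod{p^N}$, a device which appears over $\Q$ in
\cite{lw}. Cohomology with such a type is supported on the supersingular points
modulo $\ell$, as in Boyer's trick (see \cite{ht}, \cite{shin}). This allows us
to apply the classical Jacquet--Langlands correspondence.

Section \ref{defs} fixes our conventions. The Eisenstein series are constructed
in section \ref{coherent} and moved to \'etale cohomology in section
\ref{etale}. In section \ref{global} we prove the theorem. The ``only if''
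direction is deduced there, by a standard argument, from local results of
Gee--Liu--Savitt and Wang.

\section{Definitions}\label{defs}
\subsection{}
Let $d=[F:\Q]$, let $C$ be the completion of $\overline{\Q}_p$, and fix an
isomorphism $C\cong\CC$. Let $\I=\coprod_{v|p}\I_v$ be the set of embeddings
$\tau:F\to C$, which we also regard as real embeddings. For $z\in F$ and
$n\in\Z^\I$ we write $z^n=\prod\tau(z)^{n_\tau}$. An integer also denotes the
corresponding constant tuple, and $\Nm$ is the norm. Let $L\subset C$ be the
completed maximal unramified extension of the field generated over $\Q_p$ by the
$\tau(F)$. Its ring of integers is $\bigO$ and its residue field is $\F=\Fpbar$.

We use the normalisations of \cite{gee}. Let $D$ be a totally definite
quaternion algebra over $F$ whose set $\Sigma$ of finite ramified places
contains no place above $p$. Let $U=\prod U_v$ be a compact open subgroup of
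$D_f^\times=(D\otimes_F\A_F^f)^\times$ which is maximal at $\Sigma$ and at $p$.
For a representation $\sigma$ of $U$, let $S_\sigma(U)$ be the space of functions
$f:D^\times\backslash D_f^\times\to\sigma$ with $f(gu)=\sigma(u)^{-1}f(g)$ for
$u\in U$.

We will often use Chevalley's theorem \cite{che}: a subgroup of finite index in
$\bigO_F^\times$ contains all the units which are $1$ modulo some ideal, and this
ideal may be chosen prime to any given finite set of places. In particular, by
shrinking $U$ we can arrange that the groups $D^\times\cap gUg^{-1}$ are central
and act trivially on the coefficients under consideration. Then $S_\sigma(U)$ is
exact in $\sigma$.

The algebra $\T=\bigO[T_v,S_v^{\pm1}]$, with $v$ outside a sufficiently large
finite set, acts through the double cosets of
$\bigl(\begin{smallmatrix}\pi_v&0\\0&1\end{smallmatrix}\bigr)$ and
$\bigl(\begin{smallmatrix}\pi_v&0\\0&\pi_v\end{smallmatrix}\bigr)$. Let
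$\m_{\rhobar}$ be the maximal ideal modulo which $X^2-T_vX+\Nm v\,S_v$ is the
characteristic polynomial of $\rhobar(\Frob_v)$, where $\Frob_v$ is an
arithmetic Frobenius.

\begin{defn}
A semisimple $\rhobar$ is \emph{modular of weight $\sigma$ for $D$} if
$S_\sigma(U)_{\m_{\rhobar}}\neq0$ for some $U$. It is \emph{modular of weight
$\sigma$} if this holds for some $D$.
\end{defn}

An eigenform can always be chosen to have a central character, so for
irreducible $\rhobar$ this is the definition in \cite{gee}.

For $a\in\Z^\I$ and $b\in\Z_{\ge1}^\I$ put
$$V_{a,b}=\bigotimes_{\tau\in\I}\det{}^{a_\tau}\Sym^{b_\tau-1}\bigO^2,$$
where $\GL_2(\bigO_F\otimes\Z_p)$ acts on each factor through $\tau$. We call $b$
\emph{restricted} if all $b_\tau\le p$ and if, among the $\tau\in\I_v$ inducing a
given embedding of the residue field $k_v$, at most one has $b_\tau>1$. The
weights are exactly the representations $\sigma_{a,b}=V_{a,b}\otimes\F$ with $b$
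restricted. For $\tau\in\I_v$ let $\omega_\tau:I_{F_v}\to\F^\times$ correspond
to the reduction of $\tau$ under local class field theory, with uniformisers
corresponding to geometric Frobenius elements. Thus
$\epsbar|_{I_{F_v}}=\prod_{\tau\in\I_v}\omega_\tau$.

\begin{defn}\label{W}
Let $\rhobar=\chi_1\oplus\chi_2$. A weight $\sigma_{a,b}$ lies in $W(\rhobar)$ if
we can write $b=\alpha+\beta$, where $\alpha,\beta\in\Z_{\ge0}^\I$ have disjoint
supports, in such a way that for all $v|p$
$$\chi_1|_{I_{F_v}}=\prod_{\tau\in\I_v}\omega_\tau^{a_\tau+\alpha_\tau},\qquad
\chi_2|_{I_{F_v}}=\prod_{\tau\in\I_v}\omega_\tau^{a_\tau+\beta_\tau}.$$
\end{defn}

\subsection{Relation to the conjectural sets of weights}
Definition \ref{W} says that each $\rhobar|_{G_{F_v}}$ lifts to a sum of two
crystalline characters with Hodge--Tate weights $\{a_\tau,a_\tau+b_\tau\}$, where
the cyclotomic character has weight $1$. This is the recipe of \cite{bdj},
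\cite{schein} and \cite{gls} for a split local representation. Their set $J$
corresponds to the support of $\alpha$.

\section{Geometric analysis - coherent cohomology}\label{coherent}
Throughout sections \ref{coherent} and \ref{etale} we fix a finite set $\Sigma$
of finite places prime to $p$, and $\alpha,\beta\in\Z_{\ge0}^\I$ with disjoint
supports. We put $k=1+\alpha+\beta$.

\subsection{Hilbert modular varieties}\label{hmv}
We recall some facts from \cite{rx} and \cite{dia}, which are classical if
$F=\Q$. Let $\A$ be the ring of finite adeles of $F$ away from $p$, let $\Ohat$
be its maximal compact subring, and let $\bigO_{(p)}=\bigO_F\otimes\Z_{(p)}$. Let
$U=U^p\GL_2(\bigO_F\otimes\Z_p)$, with $U^p\subset\GL_2(\Ohat)$ sufficiently
small.

The Pappas--Rapoport model $\widetilde X_U$ over $\bigO$ classifies, up to
prime-to-$p$ isogeny, abelian schemes $A$ of dimension $d$ with an
$\bigO_F$-action and the following data:
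\begin{itemize}
\item a prime-to-$p$ quasi-polarisation $\lambda$;
\item a $U^p$-orbit of isomorphisms $\eta:\A^2\to V^pA$;
\item a filtration of the Hodge bundle $\mathcal E$ whose graded pieces are line
bundles $\mathcal L_\tau$ on which $\bigO_F$ acts through $\tau$.
\end{itemize}
It is smooth of relative dimension $d$, and its components are indexed by
$\A^\times/\det U^p$. The transition maps in the tower are finite \'etale. An
element $g\in\GL_2(\A)$ acts on the tower by $\eta\mapsto\eta g$. A totally
positive $\nu\in\bigO_{(p)}^\times$ acts by $\lambda\mapsto\nu\lambda$, and we
write $\langle\nu\rangle$ for the resulting operator. The group of such $\nu$,
modulo $(U\cap F^\times)^2$, acts freely. The quotient is the Hilbert modular
variety $X_U$, with
$$X_U(\CC)=\GL_2(F)_+\backslash\mathfrak H^d\times\GL_2(\A_F^f)/U.$$

Put $\mathcal L^k=\bigotimes\mathcal L_\tau^{k_\tau}$, let
$M_k(U,R)=H^0(\widetilde X_U\otimes R,\mathcal L^k)$, and let $M_k(R)$ be the
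direct limit over $U$. For $z\in\bigO_{(p)}^\times$, multiplication by $z$
identifies $(A,z^2\lambda,\eta)$ with $(A,\lambda,\eta z)$. So the central
element $z\in\GL_2(\A)$ acts on $M_k(R)$ by
\begin{equation}\label{centre}z^{-k}\langle z^2\rangle.\end{equation}

Fix a sufficiently small level $U^0$ which is maximal at $\Sigma$. We only
consider $U\subset U^0$. A \emph{constant} is a quantity independent of $U$ and
of the integer $N$ below. Suppose that a map of vector bundles on
$\widetilde X_{U^0}$ is defined over $L$ and commutes with the
$\langle\nu\rangle$ up to units. There are finitely many components modulo the
$\langle\nu\rangle$, so \emph{a constant power of $p$ makes the map integral at
every level}.

Let $\mathfrak d$ be the different of $F$, generated by an idele $\delta$. We take
$q$-expansions at the Tate object
$(\mathbb G_m\otimes\mathfrak d^{-1})/q^{\bigO_F}$. Analytically this is
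$(F\otimes\CC)/\Lambda$, where
$$\Lambda=\bigO_Fz+\mathfrak d^{-1},\qquad q^\xi=e^{2\pi i\tr(\xi z)},\qquad
\eta(y,m)=yz+\delta^{-1}m\qquad(z\in\mathfrak H^d).$$
Every cusp is a translate of this one by some $g$ and $\nu$.

\subsection{Eisenstein series modulo $p^N$}\label{eis}
Fix $N\ge2$. Let $\q\ne\bigO_F$ be an ideal prime to $p$, and let
$Z\subset\Ohat^\times$ be the group of elements which are $1$ modulo $\q$. By
Chevalley's theorem we may choose $\q$ so that every element of
$$\Gamma=\bigO_F^\times\cap Z\cong\Z^{d-1}$$
is totally positive and is $1$ modulo $p^N$.

\begin{defn}
A locally constant, compactly supported function $\Phi:\A^2\to\bigO$ is
\emph{admissible} if it is invariant under the scalars $Z$, if $\Phi(0)=0$, and
if there are an $\Ohat$-lattice $T\subset\A^2$ and a non-trivial character
$\kappa$ of $T$ such that $\Phi(w+t)=\kappa(t)\Phi(w)$ for all $t\in T$.
\end{defn}

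We let $\GL_2(\A)$ act by $(g\Phi)(w)=\Phi(g^{-1}w)$. Let
$\mathbf e:\A\to\bigO^\times$ be the prime-to-$p$ part of the character
$m\mapsto e^{2\pi i\tr(m/\delta)}$. Give $\Ohat$ volume one, and put
$$\widehat\Phi(x,y)=\int_\A\Phi(y,m)\,\mathbf e(xm)\,dm.$$

\begin{thm}\label{E}
There is a non-zero $\gamma\in\bigO$, independent of $N$ and $\q$, with the
following property. To each admissible $\Phi$ one can attach
$E(\Phi)\in M_k(\bigO/p^N)$, linearly in $\Phi$ for fixed $(T,\kappa)$, so that:
\begin{enumerate}
\item $gE(\Phi)=E(g\Phi)$ and $\langle\nu\rangle E(\Phi)=\nu^\beta E(\Phi)$, and
$z\in\bigO_{(p)}^\times$ acts on $E(\Phi)$ by $z^{\beta-\alpha-1}$;
\item apart from its constant term, the $q$-expansion of $E(\Phi)$ is
$$\pm\gamma\sum_{(x,y)}\sgn(\Nm y)\,\widehat\Phi(x,y)\,x^\alpha y^\beta q^{xy}.$$
The sum is over the pairs in $\bigO_{(p)}^2$ with $xy$ totally positive, modulo
$(x,y)\sim(ux,u^{-1}y)$ for $u\in\Gamma$.
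\end{enumerate}
\end{thm}

We construct $E(\Phi)$ and prove (1) here. Part (2) is proved in section
\ref{qexp}. The first step is a variant of the construction in \cite[\S2]{ks}.

\begin{proof}[Construction, and proof of (1)]
Work over an affine open subset of $\widetilde X_U$, with $U$ small enough to
trivialise the prime-to-$p$ torsion which occurs below. Choose $A$ in its isogeny
class so that its prime-to-$p$ Tate module is $\eta(T)$. The character $\kappa$
defines a line bundle $\mathcal K$ on $A$, namely the $\kappa$-eigenspace in the
structure sheaf of an \'etale isogeny onto $A$. The support of $\Phi$ modulo $T$
is a finite \'etale subscheme $\mathcal D\subset A$ of non-zero prime-to-$p$
torsion points, and $\Phi$ is a section of $\mathcal K|_{\mathcal D}$.

Let $\mathcal P$ be the Poincar\'e bundle, let $n\ge N$, and put $B=A^\vee[p^n]$.
The bundle $\mathcal K$ is canonically trivial on $A[p^n]$. The bundle
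$\mathcal P$ is canonically trivial on $\mathcal D\times B$, because a biextension
of two groups of coprime orders has a unique trivialisation. On $A\times B$
consider
$$\mathcal M=\mathcal P\otimes\mathcal K\otimes\det\mathcal E.$$
It is equivariant for the action of $u\in\Gamma$ by $(u,u^{-1})$. On each
geometric fibre over $B$ it is a non-trivial torsion line bundle, since $\kappa$
is non-trivial of order prime to $p$. Hence $R\Gamma(A\times B,\mathcal M)=0$.

Cohomology with supports in $\mathcal D\times B$ is concentrated in degree $d$.
So, in the derived category of $\Gamma$-modules,
$$R\Gamma((A\setminus\mathcal D)\times B,\mathcal M)\cong
H^d_{\mathcal D\times B}(A\times B,\mathcal M)[1-d].$$
Since $\det\mathcal E$ pulls back to the relative canonical bundle of $A$, the
Gysin map sends $\Phi$ to a $\Gamma$-invariant element of the group on the right.
This gives an equivariant class of degree $d-1$ on
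$(A\setminus\mathcal D)\times B$. Restrict it to the affine scheme
$A[p^n]\times B$ and cap with the fundamental class of $\Gamma$. We obtain an
element of the coinvariants
$$\EK_n(\Phi)\in H^0(A[p^n]\times A^\vee[p^n],\mathcal P)_\Gamma\otimes\det\mathcal E.$$

Every step is linear in $\Phi$ and commutes with base change. Every step also
commutes with pullback along a prime-to-$p$ isogeny on which $\kappa$ remains
non-trivial, because such an isogeny is \'etale and identifies the $p$-divisible
groups together with their Poincar\'e bundles. Two choices of $T$ may be compared
with their sum. Thus $\EK_n(\Phi)$ is globally defined, and depends only on the
isogeny class of $A$ and on the function $\Phi\circ\eta^{-1}$ on $V^pA$. In
particular it does not depend on $\lambda$.

Now let $r=\sum(\alpha_\tau+\beta_\tau)$, and let $\mathcal J$ be the vector bundle
of jets of order $r$ of sections of $\mathcal P$ at the origin of $A\times A^\vee$.
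An element $z\in\bigO_{(p)}^\times$ acts on $\mathcal J$ through $(z,z^{-1})$. Write
$\mathcal L'_\tau$ for the analogue of $\mathcal L_\tau$ for $A^\vee$. Then
$\mathcal J[1/p]$ has a filtration with graded pieces
$\mathcal L^{\alpha'}\otimes\mathcal L'^{\beta'}$, where
$\sum(\alpha'_\tau+\beta'_\tau)\le r$, and $z$ acts on such a piece by
$z^{\alpha'-\beta'}$. As $\alpha$ and $\beta$ have disjoint supports, the
character $z^{\alpha-\beta}$ occurs exactly once. Hence there is a unique
equivariant projection
$$\pr:\mathcal J[1/p]\to\mathcal L^\alpha\otimes\mathcal L'^\beta[1/p]\cong
\mathcal L^{\alpha+\beta}[1/p].$$
The last isomorphism is given by $\lambda$, and is multiplied by $\nu^\beta$ when
$\lambda$ is multiplied by $\nu$. Choose a constant $c_0$ such that $p^{c_0}\pr$ is
integral.

Modulo $p^N$, the $r$th infinitesimal neighbourhood of the origin lies in
$A[p^n]\times A^\vee[p^n]$ for large $n$. Also $p^{c_0}\pr$ factors through the
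$\Gamma$-coinvariants modulo $p^N$, because $u^{\alpha-\beta}\equiv1$ for
$u\in\Gamma$. Since $\det\mathcal E=\mathcal L^1$, we may put
$$E(\Phi)=p^{c_0}\pr(\EK_n(\Phi))\in M_k(\bigO/p^N).$$
The first two assertions of (1) hold by construction, and the third follows from
(\ref{centre}).
\end{proof}

\subsection{$q$-expansions}\label{qexp}
We first compute the class at a torsion point over $\CC$; compare
\cite[\S3]{ks}.

\begin{lemma}\label{analytic}
Let $A=(F\otimes\CC)/\Lambda'$, with coordinates $w_\tau$. Let $\Psi$ be a
$\Gamma$-invariant function on $\Lambda'\otimes\Q$ with finite support modulo
$\Lambda'$. Suppose that $\Psi(0)=0$, and that $\Psi$ transforms under $\Lambda'$
by a non-trivial character of finite order. Form the equivariant class of degree
$d-1$ with residue $\Psi$, as above. Its restriction to the origin, capped with
the fundamental class, is
$$\pm\sum_{0\ne w\in(\Lambda'\otimes\Q)/\Gamma}
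\frac{\Psi(w)}{\Nm w\,|\Nm w|^{2s}}\bigg|_{s=0}\ \bigwedge_\tau dw_\tau.$$
\end{lemma}
\begin{proof}
Let $u\in\Gamma$ act on $r\in\R_{>0}^\I$ by $u^{-2}$. The hypersurface $R_1$ given
by $\prod r_\tau=1$ is contractible, and $\Gamma$ acts on it freely and
cocompactly. So equivariant coherent cohomology is computed by
$\Gamma$-invariant currents on $A\times R_1$, with differential
$\nabla=\bar\partial+d_r$. The smooth form
$$\varphi=\bigwedge_\tau\nabla\Bigl(\frac{1-e^{-r_\tau|w_\tau|^2}}{w_\tau}\,dw_\tau\Bigr)
=\bigwedge_\tau e^{-r_\tau|w_\tau|^2}(r_\tau\,d\bar w_\tau+\bar w_\tau\,dr_\tau)\wedge dw_\tau$$
is closed and $\Gamma$-invariant. So is
$\vartheta=\sum_{w'}\Psi(w')\varphi(w-w',r)$, which is a form on
$A\times\R_{>0}^\I$ with values in the flat bundle of our character.

Restrict $\vartheta$ to $A\times tR_1$. As $t\to\infty$ it tends to
$\pm(2\pi i)^d\sum\Psi(w')\delta_{w'}$, which is the current of the Gysin class. As
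$t\to0$ it decays exponentially, by Poisson summation, because the character is
non-trivial. So the integral of $\vartheta$ over $0<t<\infty$ is, up to sign, a
primitive of the Gysin current. It is smooth away from the support of $\Psi$,
where it represents our class. The required value is therefore the value at
$s=0$ of the entire function
$$\pm\int_{\R_{>0}^\I/\Gamma}\ \sum_w\Psi(w)\,\Nm\bar w\;
e^{-\sum r_\tau|w_\tau|^2}\prod_\tau r_\tau^s\,dr_\tau.$$
For $\operatorname{Re}s$ large this unfolds to the series in the statement,
multiplied by $(\int_0^\infty e^{-r}r^s\,dr)^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}(2)]
The Tate object and its dual are uniformised by tori with character group
$\bigO_F$. Let $\mu$ and $\mu'$ be the $p^n$-torsion of these tori. On the product
of the tori, $\mathcal P$ has a unique bimultiplicative trivialisation. So the
sections of $\mathcal P$ on $\mu\times\mu'$ have a basis consisting of the characters
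$[x,y]$, with $x,y\in\bigO_F/p^n$, and $\Gamma$ permutes this basis. Trivialise
$\det\mathcal E$ by the product of the logarithmic differentials of a basis of
characters. Analytically this generator is $\pm(2\pi i)^d\sqrt{\Nm\mathfrak d}\,\bigwedge dw_\tau$.

We claim that, apart from its constant term, the restriction of $\EK_n(\Phi)$ to
$\mu\times\mu'$ is
\begin{equation}\label{measure}
\pm\sum_{(x,y)}\sgn(\Nm y)\,\widehat\Phi(x,y)\,[\pm x,\pm y]\,q^{xy},
\end{equation}
where the signs depend only on conventions. The coinvariants of a permutation
module are free, so we may check this over $\CC$. We may also replace $\Gamma$ by
a subgroup of finite index, since this applies the injective transfer map to both
sides. So we may assume that $\Gamma$ acts trivially on $\mu\times\mu'$, and
evaluate at a point $(t,t')$.

The point $t'$ is a character of $\bigO_F/p^n$, and its line bundle is that of the
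character $yz+m\mapsto t'(y)$. Represent $t$ by an element of
$F\subset F\otimes\CC$ which lies in $\eta(\ker\kappa)$ away from $p$. After
translating by $t$, the value we want is given by Lemma \ref{analytic} with
$$\Psi(w)=\Phi(\eta^{-1}w)\,t'(y)\,1_{\Lambda\otimes\Z_p}(w+t),\qquad w=yz+m.$$
This is one of Hecke's holomorphic Eisenstein series of weight one. Its expansion
is found by Poisson summation in $m$ (see \cite[Ch.~III]{katz}). The non-constant
part is
$$(-2\pi i)^d\sqrt{\Nm\mathfrak d}\sum_{(x,y)\in F^2/\Gamma,\ xy\gg0}
\sgn(\Nm y)\,\widehat\Psi(x,y)\,q^{xy},$$
where $\widehat\Psi$ is the Fourier transform in $m$ over all the finite adeles.
Away from $p$ this transform is $\widehat\Phi$. At $p$ it is $t(x)^{-1}t'(y)$,
supported on integral $x$ and $y$. This proves (\ref{measure}).

In logarithmic coordinates we have
$[x,y]=\exp\sum_\tau(\tau(x)w_\tau+\tau(y)w'_\tau)$, and $\pr$ extracts the
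coefficient of $w^\alpha w'^\beta$. So $p^{c_0}\pr[x,y]=\gamma x^\alpha y^\beta$ for a
non-zero constant $\gamma$, which is integral as we see by taking $x=y=1$. Applying
this to (\ref{measure}) modulo $p^N$ gives the result.
\end{proof}

\subsection{Forms of cuspidal type}\label{type}
Let $\ell\equiv-1\pmod{p^N}$ be a prime. Consider the functions
$\mathbb P^1(\F_\ell)\to\Z/p^N$ with sum zero, modulo the constants. They form a
self-dual representation of $\GL_2(\F_\ell)$, free of rank $\ell-1$, which has no
invariants or coinvariants under any subgroup of order $\ell$. Its reduction is
absolutely irreducible, as it is already so for a Borel subgroup. Let $\theta$ be a
character of $\F_{\ell^2}^\times/\F_\ell^\times$ of order $p^N$. Comparing Brauer
characters, we see that this is also the reduction of the cuspidal representation
$\Theta(\theta)$.

If $\ell$ splits completely in $F$, we let $\Theta_N$ be the tensor product of these
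$\Z/p^N$-modules over the places $v|\ell$. It is a representation of
$G=\GL_2(\bigO_F/\ell)$, and we put $\Thetabar=\Theta_N\otimes\F$. If $U$ is maximal
at $\ell$, we write $U(\ell)$ for the kernel of $U\to G$.

For the rest of sections \ref{coherent} and \ref{etale}, let
$\chi:G_F\to\F^\times$ be a totally odd character, unramified at $\Sigma$, with
$$\chi|_{I_{F_v}}=\prod_{\tau\in\I_v}\omega_\tau^{\beta_\tau-\alpha_\tau}\quad\text{for all }v|p.$$
Put $\m=\m_{1\oplus\chi}$.

\begin{prop}\label{form}
For each $N\ge2$ there are a totally split prime $\ell\equiv-1\pmod{p^N}$ prime to
$\Sigma$, a level $U$ maximal at $\Sigma$ and $\ell$ with
$U\cap F^\times\subset\Gamma$, and a $G$-equivariant map
$$f:\Theta_N\to M_k(U(\ell),\bigO/p^N)$$
with the following properties. Its image consists of cusp forms and is killed by a
power of $\m$. We have $\langle\nu\rangle f=\nu^\beta f$. Some form in its image has
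a $q$-expansion coefficient equal to $\gamma$ times a unit.
\end{prop}
\begin{proof}
Choose $\q$ prime to $\Sigma$ and divisible by the prime-to-$p$ conductor of $\chi$.
Let $H$ be the totally real ray class field of $F$ modulo $\q p^N$, so that
$$\mathcal C=\Gal(H/F)=\A^\times/Z\cdot\{z\in\bigO_{(p)}^\times:z\equiv1\bmod p^N\}.$$
Here $\pi_v$ corresponds to $\Frob_v$. By Theorem \ref{E}(1), the centre $\A^\times$
acts on each $E(\Phi)$ through $\mathcal C$. Let $\ell$ be a large prime whose
Frobenius in the Galois closure of $H(\zeta_{p^N})$ over $\Q$ is a complex
conjugation. Then $\ell\equiv-1\pmod{p^N}$, and $\ell$ splits completely in $H$.

Given functions $\phi_v$ on $\mathbb P^1(\F_\ell)$ for $v|\ell$, define
$\Phi_\phi$ as the product of the following local factors.
\begin{itemize}
\item At $\q$, we take
$\Nm\q^{-1}1_{1+\q}(y)\,1_{\q^{-1}}(m)\,\mathbf e(-m/\ell)$. Its transform is
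$1_{1+\q}(\ell x)1_{1+\q}(y)$.
\item At $v|\ell$, we take $\phi_v([y:m])$ on the primitive vectors of
$\bigO_{F_v}^2$, and zero elsewhere.
\item At every other $v$, we take the characteristic function $1_v$ of
$\bigO_{F_v}^2$.
\end{itemize}
The factor at $\q$ makes $\Phi_\phi$ admissible, and the same is true for any other
choice of $Z$-invariant factors away from $\q$. The map $\phi\mapsto E(\Phi_\phi)$ is
multilinear and $G$-equivariant, and takes values in $M_k(U(\ell),\bigO/p^N)$ for
some $U$ as in the statement.

Suppose that $\phi_v=1$ for some $v|\ell$. Then the factor at $v$ is
$1_v-\pi_v1_v$. As $\pi_v$ is trivial in $\mathcal C$, we get $E(\Phi_\phi)=0$. So our
map induces a map $f_0$ on $\Theta_N$.

Counting lattices gives $T_v1_v=(1+\Nm v\,S_v)1_v$, so $T_v=1+\Nm v\,S_v$ on the
image of $f_0$ for $v\nmid p\q\ell$. Let $e\in\bigO[\mathcal C]$ be the idempotent
belonging to the totally even character $\chi\epsbar^{-1}$, and put $f=ef_0$. Then
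$f$ is killed by a power of $\m$, and $\langle\nu\rangle f=\nu^\beta f$. By Theorem
\ref{E}, the forms in its image are holomorphic at every cusp. The constant term
at a cusp is invariant under a subgroup of order $\ell$ in each factor of $G$, so it
vanishes on $\Theta_N$.

Finally take $\phi_v=1_{[1:0]}-1_{[1:1]}$ for all $v|\ell$. The transform of the
factor at $v$ is
$$\ell^{-1}1_{\bigO_{F_v}^\times}(y)\,1_{\bigO_{F_v}}(\ell x)\,(1-\mathbf e_v(xy)).$$
For $z\in\A^\times$, consider the coefficient of $q^{1/\ell}$ in $zf_0(\phi)$. A pair
$(x,y)$ with $\ell xy=1$ contributes only if $\widehat\Phi_\phi(zx,z^{-1}y)\ne0$. This
forces $y\in\bigO_{(p)}^\times$ and $z^{-1}y\in Z$. So the coefficient vanishes unless
$z$ lies in the image $\mathcal C_0$ of $\bigO_{(p)}^\times$ in $\mathcal C$. For $z=1$
exactly one $\Gamma$-orbit contributes, and the coefficient is $\gamma$ times a unit.

The group $\mathcal C_0$ acts on $f_0$ by $z^{\beta-\alpha-1}$, and by class field
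theory this character lifts $\chi\epsbar^{-1}|_{\mathcal C_0}$. Now $e$ is a twisted
average over the prime-to-$p$ part $\mathcal C'$ of $\mathcal C$. So it multiplies our
coefficient by the unit $[\mathcal C':\mathcal C'\cap\mathcal C_0]^{-1}$.
\end{proof}

\begin{rem}\label{wtone}
We have allowed $\alpha_\tau=\beta_\tau=0$. Take $N$ large and pass to the socle of
the $\T$-module generated by the image of $f$. This gives a cuspidal Katz eigenform
over $\F$ of weight $k$ and level prime to $p$ attached to $1\oplus\chi$, including
when $k$ is a partial weight one.
\end{rem}

\section{Geometric analysis - \'etale cohomology}\label{etale}
\subsection{Hodge--Tate theory up to bounded torsion}
The point of the following proposition is that $c$ depends on nothing but the
dimension and the base.

\begin{prop}\label{HT}
For each $n$ there is an integer $c$, depending only on $n$ and $\bigO$, with the
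following property. Let $\overline Y$ be smooth and proper over $\bigO$ of relative
dimension $n$. Let $G$ be a finite group acting on $\overline Y$, and acting freely
on a quasi-projective open subscheme $Y$. Let $\Theta$ be a finite free
$\Z/p^N$-module with a $G$-action, and let
$\xi\in H^0(\overline Y,\Omega^j\otimes\Theta)^G$. Let $t$ be an $\bigO$-linear
combination of finite \'etale self-correspondences of $(Y/G,\Theta)$ which kills
$H^j((Y/G)_C,\Theta)\otimes\bigO$. Then $p^ct(\xi|_Y)=0$.
\end{prop}
\begin{proof}
In this proof ``bounded'' means killed by a power of $p$ depending only on $n$ and
$\bigO$. Let $\mathrm{sp}$ be the map from the \'etale site of the adic space
$\overline Y_C$ to that of the formal completion of $\overline Y_{\bigO_C}$. Put
$\mathcal H^i=R^i\mathrm{sp}_*(\bigO^+/p^N)$. We use three facts.
\begin{enumerate}
\item The map $R\Gamma(\overline Y_C,\Z/p^N)\otimes\bigO_C\to
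R\Gamma(\overline Y_C,\bigO^+/p^N)$ is an almost isomorphism
(\cite[Theorem 5.1]{scholze} and d\'evissage).
\item There are functorial maps $(\Omega^i/p^N)\otimes_\bigO\bigO_C(-i)\to\mathcal H^i$
with bounded kernel and cokernel. This goes back to Faltings. It follows from
\cite[Theorem 8.3]{bms}, which identifies the cohomology sheaves of
$L\eta_{\zeta_p-1}R\mathrm{sp}_*\widehat\bigO^+$ with $\Omega^i\{-i\}$.
\item For $0<|i|\le n$ and any finite length $\bigO$-module $M$, the group
$(M\otimes_\bigO\bigO_C(i))^{G_L}$ is bounded. Indeed $C(i)$ has no continuous $H^0$
or $H^1$ by \cite[\S3.3]{tate}. So the coboundary map from $C(i)$ to the Banach space
of continuous cocycles is bijective, and hence has a bounded inverse. This gives the
claim for cyclic $M$, and so for all $M$.
\end{enumerate}

Consider the spectral sequence in $G$-equivariant cohomology
$$E_2^{s,i}=H^s_G(\overline Y,\mathcal H^i\otimes\Theta)\Longrightarrow
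H_G^{s+i}(\overline Y_C,\bigO^+/p^N\otimes\Theta).$$
It is $\bigO_C$-linear and $G_L$-equivariant. By (2) and flat base change, $E_2^{s,i}$
agrees up to bounded kernel and cokernel with $M^{s,i}\otimes_\bigO\bigO_C(-i)$, where
$M^{s,i}$ has finite length over $\bigO$. By (3), an equivariant $\bigO_C$-linear map
between two such modules with different $i$ has bounded image. It follows by
induction on $r$ that every differential $d_r$ has bounded image, and that $E_r$
agrees with $E_2$ up to bounded kernel and cokernel.

The only differentials leaving $E_r^{0,j}$ have $r\le j+1$. Using (1), we conclude
that the edge map
$$H^j_G(\overline Y_C,\Theta)\otimes\bigO_C\to H^0(\overline Y,\mathcal H^j\otimes\Theta)^G$$
has bounded cokernel. The edge map is also defined for $Y/G$, by first restricting
to the generic fibre of its formal completion. It commutes with restriction from
$\overline Y$, and with pullback and trace along finite \'etale maps. Hence the image
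of $t(\xi|_Y)$ in $H^0(Y/G,\mathcal H^j\otimes\Theta)$ is bounded. The result follows
from (2).
\end{proof}

\subsection{Kuga--Sato varieties}
Assume now that $b=\alpha+\beta$ is restricted, so that $k=b+1\ge2$. Put
$\sigma=\sigma_{-\alpha,b}$ and $h=\sum(b_\tau-1)$. Let $\ell$, $U$ and $f$ be as in
Proposition \ref{form}.

Choose a group $\mathcal N$ of totally positive $\nu\equiv1\pmod{p^N}$ which maps
isomorphically onto a subgroup of finite index in the group of fractional ideals
prime to $p$. It permutes the components of $\widetilde X_U$ freely, with finitely
many orbits. Put
$$X'=\widetilde X_U/\mathcal N,\qquad X''=\widetilde X_{U(\ell)}/\mathcal N.$$
Then $X''\to X'$ is a $G$-torsor, and $f$ descends to $X''$. Also $X'\to X_U$ is a
torsor under a finite group $\Delta$ generated by the $\langle\nu\rangle$. Let $A$ be
the universal abelian scheme with prime-to-$p$ Tate module $\eta(\Ohat^2)$, and let
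$Y$ be its $h$th fibre power over $X''$. Thus $Y/G$ is its $h$th fibre power over
$X'$.

Elements of $\bigO_F$ prime to $p$ act on the cohomology of a fibre of $A$, with
coefficients in $L$, through the distinct characters $z^n$ with $0\le n_\tau\le2$.
Let $H_\tau\subset H^1$ be the eigenspace of $\tau$. Using these elements and
permutations of the factors, we find an $\bigO$-linear combination $\Pi$ of
prime-to-$p$ isogenies of $A^h$ which acts on the cohomology of the fibres as
$p^{c_1}$ times a projector onto
$$\bigotimes_\tau\Sym^{b_\tau-1}H_\tau.$$
Here $c_1$ is a constant. Let $\mathcal V$ be the image of $\Pi$ on the cohomology of
the fibres with coefficients in $\bigO$.

Over $L$, the Kodaira--Spencer isomorphism
$\bigotimes_\tau\mathcal L_\tau\otimes\mathcal L'_\tau\cong\Omega^d_{X''}$ is independent
of $\lambda$. It identifies $\mathcal L^k$ with a direct summand of
$\Omega^d_{X''}\otimes\bigwedge^h(\mathcal E^{\oplus h})$ on which $\Pi=p^{c_1}$. The
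pullback of the latter bundle to $Y$ is a subbundle of $\Omega_Y^{d+h}$. After
multiplication by a constant power $p^{c_2}$, both the inclusion of the summand and
the projection onto it are integral. So $f$ gives a form
$$\xi\in H^0(Y,\Omega^{d+h}\otimes\Theta_N)^G,\qquad
\Pi\xi=p^{c_1}\xi,\qquad\langle\nu\rangle\xi=\nu^{\beta-1}\xi.$$
This construction commutes with $\T$, and if $p^m\xi=0$ then $p^{m+2c_2}f=0$.

\begin{lemma}\label{compact}
There is a $G$-equivariant open immersion of $Y$ into a smooth proper $\bigO$-scheme
$\overline Y$ such that $\xi$ extends to a $G$-invariant form on $\overline Y$.
\end{lemma}
\begin{proof}
On each component of $X'$ some multiple of $\lambda$ is a polarisation of degree
prime to $p$. So the component maps to a Siegel moduli scheme with good reduction at
$p$. By \cite[Theorem VI.1.1]{fc} and \cite[Theorem 2.15]{lan}, the $h$th power of
the universal abelian scheme extends to a proper log smooth scheme over a toroidal
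compactification of the Siegel scheme. Its relative logarithmic differentials are
pulled back from $\mathcal E^{\oplus h}$.

Let $\overline X$ be the toroidal compactification of $X''$ given by a sufficiently
fine cone decomposition for $X'$. It is log smooth over $\bigO$, and it maps
$G$-invariantly to the Siegel compactification. Pulling back in fine saturated log
schemes, we get a proper log smooth $\bigO$-scheme with a $G$-action whose interior is
$Y$. A $G$-invariant subdivision of its fan (see \cite[\S5]{niz}) gives a smooth
$\overline Y$ in which the boundary is a relative normal crossings divisor. This step
does not change the logarithmic differentials.

The forms in the image of $f$ are cuspidal. So on an affine open subset of
$\overline X$ they lift to sections of $\mathcal L^k$ over $\bigO$ which vanish along
the boundary. Consider the $(d+h)$-form attached to such a lift. On the generic fibre
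it is a logarithmic form which vanishes along the boundary of $\overline Y$, so it is
regular there. It is also regular on $Y$. Thus it is regular outside codimension two,
and hence everywhere. The reductions of these forms modulo $p^N$ glue, and the result
is $G$-invariant, because $Y$ is dense in each fibre of $\overline Y$.
\end{proof}

\begin{prop}\label{nonzero}
If $N$ is sufficiently large, then
$H^*(X_U(\CC),\sigma\otimes\Thetabar)_\m\ne0$.
\end{prop}
\begin{proof}
Suppose that this cohomology vanishes. Adjoin the $\langle\nu\rangle$ to $\T$, and let
$\m'$ be generated by $\m$ and the elements $\langle\nu\rangle-\nu^{\beta-1}$.

The standard representation of $\GL_2(\bigO_F\otimes\Z_p)$ corresponds to the local
system $T_pA$. So $H_\tau$ corresponds to $\det^{-1}\otimes L^2$, and rationally
$V_{-\alpha,b}$ corresponds to
$\bigotimes\det^{\beta_\tau-1}\Sym^{b_\tau-1}H_\tau$. On $X'_C$ the Weil pairing of
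$\lambda$ trivialises $\det$, and $\langle\nu\rangle$ multiplies this pairing by $\nu$.
As $\sigma$ is irreducible, its pullback to $X'_C$ is $\mathcal V\otimes\F$, with
$\Delta$ acting by $\nu^{1-\beta}\langle\nu\rangle$.

It follows that $H^*(X'_C,\mathcal V\otimes\Thetabar)_{\m'}=0$. Otherwise the lowest
non-zero group would have non-zero $\Delta$-invariants, and these would survive in the
Hochschild--Serre spectral sequence for $X'\to X_U$. By d\'evissage,
$H^*(X'_C,\mathcal V\otimes\Theta_N)_{\m'}=0$.

Now $\Pi$ acts on the $E_2$ terms of the Leray spectral sequence for $Y/G\to X'$
through these last groups. Put $s=2dh+1$. Then $\Pi^s$ kills
$H^{d+h}((Y/G)_C,\Theta_N\otimes\bigO)_{\m'}$. So there is some $t\notin\m'$ such that
$t\Pi^s$ kills all of $H^{d+h}((Y/G)_C,\Theta_N\otimes\bigO)$. After multiplying $t$ by
a unit, we may assume that it is a polynomial in the $S_v^{-1}$, $S_v^{-1}T_v$ and
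$\langle\nu\rangle$. These are given by finite \'etale correspondences of $Y/G$.

By Proposition \ref{HT} and Lemma \ref{compact}, we have $p^ct\Pi^s\xi=0$ for a
constant $c$. A power of $\m'$ kills $\xi$, so $p^{c+sc_1}\xi=0$. Hence
$p^{c+sc_1+2c_2}f=0$, and Proposition \ref{form} gives
$$p^{c+sc_1+2c_2}\gamma\equiv0\pmod{p^N}.$$
The left hand side is a non-zero constant, so this is false for large $N$.
\end{proof}

\subsection{Nearby cycles at $\ell$}
\begin{prop}\label{middle}
Let $\ell$ be as above, and let $U$ be sufficiently small and maximal at $\ell$. Let
$\sigma$ be a finite-dimensional smooth $\F$-representation of
$\GL_2(\bigO_F\otimes\Z_p)$ which is trivial on $U\cap F^\times$. Then
$H^i(X_U(\CC),\sigma\otimes\Thetabar)=0$ for $i\ne d$.
\end{prop}
\begin{proof}
Use the smooth model of $X_U$ at $\ell$, whose components are finite \'etale quotients
of components of a moduli scheme of PEL type. By \cite[Corollary 5.20]{ls}, the mod
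$p$ cohomology of the generic fibre of such a scheme, with any level at $\ell$, is
computed by the nearby cycles on the normalised integral model. By Hochschild--Serre,
our groups are therefore the cohomology groups of $R\Psi(\sigma\otimes\Thetabar)$ on
the special fibre. The shift of this complex by $d$ is perverse
\cite[Corollaire 4.5]{ill}. So it is enough to show that it has finite support.

By \cite[Corollary 3.5]{ber}, its stalk at a closed point $x$ is the cohomology of the
residue polydisc of $x$. By Serre--Tate theory this polydisc is
$\prod_{v|\ell}\mathbb D_v$, where $\mathbb D_v$ is the deformation disc of the
$\ell$-divisible group $A_x[v^\infty]$, which has height two and dimension one. The
sheaf $\sigma$ is constant on the polydisc, and the factor of $\Thetabar$ at $v$ is
pulled back from $\mathbb D_v$.

For all but finitely many $x$, some $A_x[v^\infty]$ is ordinary. In that case
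$\mathbb D_v=\{|Q-1|<1\}$, where $Q$ is the Serre--Tate parameter, and $A[v]$ is the
Kummer extension of $\Z/\ell$ by $\mu_\ell$ with class $Q$. Its monodromy group has
order $\ell$, and so has no invariants on the factor of $\Thetabar$ at $v$. This
factor is therefore a sum of non-trivial eigensheaves of the covering $Q^{1/\ell}$.
But that covering is again an open disc, and an open disc is acyclic for $p$-torsion
coefficients over any base. So these eigensheaves have no direct image along
$\mathbb D_v$, and the stalk at $x$ vanishes.
\end{proof}

\section{Global Results}\label{global}
\subsection{}
Let $\rhobar=\chi_1\oplus\chi_2$ be totally odd. We call $D$ \emph{compatible} with
$\rhobar$ if $\rhobar|_{G_{F_v}}$ is an unramified twist of $1\oplus\epsbar$ for every
$v\in\Sigma$. Compatible algebras exist. Indeed we may take $\Sigma$ empty if $d$ is
even, and otherwise a single place whose Frobenius acts on $\rhobar\oplus\epsbar$ as
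a complex conjugation. So the theorem of the introduction follows from Theorems
\ref{elim} and \ref{exist}.

For the first we pass to a unitary group, as in \cite{blgg} and \cite{newton}, so that
there is no parity obstruction to lifting the weight.

\begin{thm}\label{elim}
If $\rhobar$ is modular of weight $\sigma$ for $D$, then $D$ is compatible with
$\rhobar$ and $\sigma\in W(\rhobar)$.
\end{thm}
\begin{proof}
Let $f\in S_\sigma(U)$ be an eigenform for $\rhobar$ with central character $\psi$.
After increasing the level at $p$, its eigenvalues lift to an automorphic
representation of $D^\times$ of weight two which is an unramified character at each
$v\in\Sigma$. Local-global compatibility at these places shows that $D$ is compatible
with $\rhobar$.

By weak approximation we may translate $f$ away from $p$ so that $f(1)\ne0$. Choose a
CM quadratic extension $E/F$ which splits $D$, and in which each $v|p$ splits as
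$ww^c$. We claim that $\psi$ extends to a character
$\mu:E^\times\backslash(\A_E^f)^\times\to\F^\times$ which is unramified at each $w^c$.
Let $K$ be a compact open subgroup which is maximal at the $w^c$ and sufficiently
small elsewhere. Suppose that $xy$ is an idele of $F$, with $x\in E^\times$ and
$y\in K$. Then $x/x^c$ is a root of unity, and is $1$ as $K$ is small. So $x$ and $y$
both come from $F$, and $\psi(xy)=1$. The claim follows because $\F^\times$ is
divisible.

Let $\mathbf U$ be the definite unitary group of rank two consisting of the elements
$gt$ of $(D^\times\times E^\times)/F^\times$ with $\Nrd(g)tt^c=1$. At a split place
$v=ww^c$ we identify $g\in\GL_2(F_v)$ with $g\cdot(1,\det g^{-1})\in\mathbf U(F_v)$.
Then $gt\mapsto\mu(t)f(g)$ is a non-zero eigenform on $\mathbf U$ of weight $\sigma$.
Its Galois representation is $\rhobar|_{G_E}\otimes(\mu^c)^{-1}$, and $\mu^c$ is
unramified at our chosen places $w|p$.

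Write $\sigma=\sigma_{a,b}$. At sufficiently small level these eigenvalues lift to an
automorphic representation of $\mathbf U$ of weight $V_{a,b}$, unramified above $p$.
Its base change to $E$ \cite[Ch.~11]{rog} is either regular algebraic, conjugate
self-dual and cuspidal, or an isobaric sum of two characters. In either case it has a
Galois representation which is crystalline at $w$ with Hodge--Tate weights
$\{a_\tau,a_\tau+b_\tau\}$ (see \cite[Theorem 3.2.3]{ch}). So an unramified twist of
$\rhobar|_{G_{F_v}}$ is the semisimplified reduction of a crystalline representation
with these weights.

For restricted $b$, the characters in a reducible reduction of such a representation
have on inertia the form given in Definition \ref{W}. After twisting to $a=0$, this is
\cite[Theorem 3.1.4]{gls} for $p>2$ and \cite[Theorem 5.3]{wang} for $p=2$.
\end{proof}

In the next proof we write weights as virtual combinations of types, as in \cite{gk}.
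We also use the level raising argument of Ribet and Taylor \cite{tay}.

\begin{thm}\label{exist}
If $D$ is compatible with $\rhobar$ and $\sigma\in W(\rhobar)$, then $\rhobar$ is
modular of weight $\sigma$ for $D$.
\end{thm}
\begin{proof}
Write $\sigma=\sigma_{a,b}$, with $b=\alpha+\beta$ as in Definition \ref{W}.
Multiplying forms by a character of the reduced norm, we may twist by $\chi_1^{-1}$,
which is unramified at $\Sigma$. So we may assume that $\rhobar=1\oplus\chi$ and
$a=-\alpha$, with $\chi$ as in section \ref{type}. Propositions \ref{nonzero} and
\ref{middle} then give $\ell$ and $U$ with
\begin{equation}\label{Hd}H^d(X_U(\CC),\sigma\otimes\Thetabar)_\m\ne0.\end{equation}

Fix $v_0|\ell$. For $P\subset\Sigma$, let $D_P$ be the totally definite quaternion
algebra whose set of finite ramified places is $P$ or $P\cup\{v_0\}$, as parity
requires. Thus $D_\Sigma=D$. We also write $U$ for the corresponding level for $D_P$,
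maximal at the ramified places. Let $\Theta_P=\bigotimes_{v|\ell}\Theta(\theta)$, except
that if $D_P$ ramifies at $v_0$ we replace the factor there by the character $\theta$
of the units of the maximal order. Put
$$M_P(\sigma)=S_{\sigma\otimes\Thetabar_P}(U)_\m,$$
computed on $D_P$. Given $v\in\Sigma\setminus P$, let $M'_P(\sigma)$ be the same space
with Iwahori level at $v$. We claim that
\begin{align}
\dim H^d(X_U(\CC),\sigma\otimes\Thetabar)_\m&=2^d\dim M_\emptyset(\sigma),\label{JL1}\\
\dim M_{P\cup\{v\}}(\sigma)&=\dim M'_P(\sigma)-2\dim M_P(\sigma).\label{JL2}
\end{align}

All the terms are additive in the representation $\sigma$ of $\prod_{v|p}\GL_2(k_v)$;
for the first this is Proposition \ref{middle}. By Brauer's theorem we may therefore
check the identities when $\sigma$ is the reduction of a representation $\varsigma$ in
characteristic zero. Each term is then the dimension of the corresponding space in
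characteristic zero, again by Proposition \ref{middle}. Because of the types at $\ell$,
only cuspidal representations contribute. By the Jacquet--Langlands correspondence,
$$\dim M_P(\overline\varsigma)=\sum_\pi\dim(\pi_f^{P,\ell}\otimes\varsigma)^{U^{P,\ell}}.$$
Here $\pi$ runs over the cuspidal representations of weight two belonging to $\m$ which
contain $\Theta(\theta)$ at each place above $\ell$, and which are unramified twists of
the Steinberg representation at $P$. Each $\pi$ with $P=\emptyset$ occurs $2^d$ times
in $H^d$, which gives (\ref{JL1}). The decomposition into old and new forms at $v$
gives (\ref{JL2}).

Return to our weight $\sigma$. By (\ref{Hd}) and (\ref{JL1}), $M_\emptyset(\sigma)\ne0$.
Suppose that $\m$ is the ideal of an eigenform $\mu\circ\Nrd$ of weight $\sigma$, with
$\mu$ a character unramified at $\Sigma$. Then this form exists on $D$ and there is
nothing to prove. So assume that this is not the case.

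By strong approximation, the degeneracy map $i:M_P(\sigma)^2\to M'_P(\sigma)$ is then
injective, since its kernel consists of forms which factor through $\Nrd$. The same
argument for the dual coefficients shows that the trace map
$i^*:M'_P(\sigma)\to M_P(\sigma)^2$ is surjective. The determinant of $i^*i$ is
$$(1+\Nm v)^2-S_v^{-1}T_v^2,$$
which lies in $\m$ because $\chi(\Frob_v)=\Nm v^{\pm1}$. So if $M_P(\sigma)\ne0$, then
$i$ and $i^*$ are not both isomorphisms, and hence
$\dim M'_P(\sigma)>2\dim M_P(\sigma)$. By (\ref{JL2}) and induction,
$M_\Sigma(\sigma)\ne0$. As $U(\ell)$ acts trivially on $\Thetabar$, we conclude that
$S_\sigma(U(\ell))_\m\ne0$ on $D$.
\end{proof}

Finally we return to characteristic zero. Let $a\in\Z^\I$ and $b\in\Z^\I_{\ge1}$ be
such that $2a_\tau+b_\tau$ is independent of $\tau$. A cuspidal automorphic
representation of $\GL_2(\A_F)$ has \emph{weight} $(a,b)$ if it is cohomological with
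coefficients in $V_{a,b}$. Its classical weight is then $b+1$.

\begin{cor}\label{lifts}
Let $(a,b)$ be as above, and let $\varsigma$ be a smooth irreducible representation of
$K_p=\GL_2(\bigO_F\otimes\Z_p)$ over $C$. The following are equivalent.
\begin{enumerate}
\item $\rhobar$ is the semisimplified residual representation of a cuspidal $\pi$ of
weight $(a,b)$ with $(\pi_p\otimes\varsigma)^{K_p}\ne0$.
\item Some Jordan--H\"older factor of the reduction of $V_{a,b}\otimes\varsigma$ lies in
$W(\rhobar)$.
\end{enumerate}
\end{cor}
\begin{proof}
Assume (1), and let $F'/F$ be a totally real quadratic extension in which every place
above $p$ splits. The base change of $\pi$ transfers to the totally definite algebra
over $F'$ which is split at all finite places. By exactness, $\rhobar|_{G_{F'}}$ is
modular of some weight $\sigma_1\otimes\sigma_2$, where each $\sigma_i$ is a
Jordan--H\"older factor as in (2). Now apply Theorem \ref{elim}.

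Assume (2), and let $\sigma$ be such a factor. After twisting by the Teichm\"uller lift
of $\chi_1^{-1}$, we have (\ref{Hd}). Shrink $U$ away from $p\ell$ until $U\cap F^\times$
acts trivially on $V_{a,b}\otimes\varsigma$. By Proposition \ref{middle} and
Hochschild--Serre, (\ref{Hd}) remains true. Take coefficients in a lattice in
$V_{a,b}\otimes\varsigma\otimes\bigotimes_{v|\ell}\Theta(\theta)$. By Proposition
\ref{middle}, the localisation of $H^d$ at $\m$ is torsion-free and non-zero. Any
automorphic representation contributing to it is supercuspidal at $\ell$, hence
cuspidal, and satisfies (1).
\end{proof}

\end{document}
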